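\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,stmaryrd,enumerate}

\newcommand{\mini}[1]{\llbracket #1\rrbracket}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\vgot}{\mathfrak{v}}
\newcommand{\e}{\mathbf{e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf\LARGE Area growth and curvature\\[2mm] of proper minimal surfaces}

\vspace*{1cm}

{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
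Let $\Ncal$ be an open Riemann surface, and let $\varphi$ be a positive non-decreasing function with $\int^\infty\frac{dr}{r\varphi(r)}<\infty$. We construct a null holomorphic curve $\Ncal\to\C^3$ whose associated minimal surfaces are uniformly proper in $\R^3$, have bounded Gauss curvature, and have area at most $r^2\varphi(r)$ in the ball of radius $r$ for all large $r$. The condition on $\varphi$ is necessary whenever $\Ncal$ is hyperbolic. We also give, in closed form, a proper minimal disc of hyperbolic type whose curvature decays at the optimal rate.

\vspace*{0.1cm}
\noindent{\bf Keywords}\hspace*{0.1cm} Proper minimal surfaces, null curves, conformal type, area growth, bounded curvature.

\vspace*{0.1cm}
\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm} 53A10; 30F20, 32H02, 53C42.
}

\section{Introduction}

A {\em null curve} on an open Riemann surface $\Ncal$ is a holomorphic immersion $F:\Ncal\to\C^3$ with $dF_1^2+dF_2^2+dF_3^2=0$. It determines a circle of isometric conformal minimal immersions $X_\vgot={\rm Re}(\vgot F):\Ncal\to\R^3$, $\vgot\in\s^1$, called its associated minimal surfaces. Given a minimal immersion $X$, we write $K$ for its Gauss curvature and $\Acal_X(r)$ for the area of $\{\|X\|<r\}$.

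This paper asks how much geometry must be added to properness before it restricts the conformal structure. Properness alone does not. Sullivan conjectured that proper minimal surfaces of finite topology are parabolic, and Morales \cite{Mo} disproved this. Alarc\'on and L\'opez then showed that every open Riemann surface is a proper minimal surface in $\R^3$ \cite{AL1}, and that infinitely many associated surfaces can be proper at once \cite{AL2}. See \cite{AFL} for the subsequent theory, and \cite{AF1,AF2} for recent versions with parameters and with symmetries.

These constructions iterate qualitative approximation theorems, and they yield no upper bound on curvature or area. (Runge approximation can in fact force very rapid area growth \cite{CMM}.) On the other hand, slow area growth does imply parabolicity, by a criterion going back to Ahlfors; see \cite{Gr}. Two questions suggest themselves:
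{\em
\begin{enumerate}
\item[{\sf (Q1)}] Is Sullivan's conjecture true for surfaces of bounded curvature? Which conformal structures do proper minimal surfaces of bounded curvature have?
\item[{\sf (Q2)}] How slowly can the area of a proper minimal surface with a prescribed conformal structure grow?
\end{enumerate}}
\noindent A third one was left open in \cite{AL2}:
{\em
\begin{enumerate}
\item[{\sf (Q3)}] If $\Ncal$ has finite topology and $(\vgot,P)\mapsto X_\vgot(P)$ is proper on $\s^1\times\Ncal$, is $\Ncal$ parabolic? Is the total curvature finite?
\end{enumerate}}

We prove the following
\begin{quote}
{\bf Main Theorem.} {\em Let $\Ncal$ be an open Riemann surface, and let $\varphi:[1,\infty)\to(0,\infty)$ be a non-decreasing function such that
\begin{equation}\label{eq:int}
\int_1^\infty\frac{dr}{r\,\varphi(r)}<\infty.
\end{equation}
Then there is a null curve $F:\Ncal\to\C^3$ such that
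\begin{enumerate}[{\sf (A)}]
\item the map $\s^1\times\Ncal\to\R^3$, $(\vgot,P)\mapsto X_\vgot(P)$, is proper,
\item $K$ is bounded, and in fact $|K|\le\|F\|^{-2+o(1)}$ at infinity, and
\item $\Acal_{X_\vgot}(r)\le r^2\varphi(r)$ for all large $r$ and all $\vgot\in\s^1$.
\end{enumerate}}
\end{quote}

For instance, every open Riemann surface, of finite or infinite topology, is a properly immersed minimal surface in $\R^3$ with bounded curvature and area growth $O(r^2(\log r)^{1+\varepsilon})$. If the integral \eqref{eq:int} diverges, then no hyperbolic surface has a proper minimal immersion with the area bound {\sf (C)}; see Proposition \ref{pro:sharp}. So the theorem settles {\sf (Q1)}, gives the exact answer to {\sf (Q2)} for every hyperbolic surface, and answers {\sf (Q3)} in the negative. To our knowledge, even for the disc no proper example with bounded curvature, or with polynomial area growth, was known.

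On the unit disc the method gives a formula. Put
\begin{equation}\label{eq:disc}
s_1=\sum_{j\ge0\text{ even}}e^{j^2}z^{j^3},\quad s_2=\sum_{j\ge1\text{ odd}}e^{j^2}z^{j^3},\quad
F=\int_0^z\big(s_1^2-s_2^2,\ \imath(s_1^2+s_2^2),\ 2s_1s_2\big)\,dz,
\end{equation}
where $\imath=\sqrt{-1}$. Then $F$ satisfies {\sf (A)}, and $|K|=O\big(1/(\|F\|^2\log\|F\|)\big)$; see Proposition \ref{pro:disc}. Up to the constant this is Milnor's threshold for hyperbolicity \cite{Mi}, so the rate is optimal. In contrast, Meeks, P\'erez, and Ros \cite{MPR} proved that complete {\em embedded} minimal surfaces with quadratic curvature decay have finite total curvature.

The proof replaces qualitative approximation by gap series. Pairs of gap series whose terms dominate alternately were used on the disc by Ramey and Ullrich \cite{RU} and by Abakumov and Doubtsov \cite{AD}, and Brito \cite{Br} used gap series to build complete minimal surfaces in a slab. The view of the period problem as a system of quadrics in a space of spinors appears in Pirola \cite{Pi}. The work here consists of carrying such series through arbitrary topology and closing their periods without losing the estimates.

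\section{Preliminaries}

\subsection{Riemann surfaces}

We fix an open Riemann surface $\Ncal$ and a nowhere vanishing holomorphic $1$-form $\theta$ on it. We write $f'=df/\theta$ and measure lengths with $|\theta|$. A {\em region} is a compact subsurface $R$ with smooth boundary, and $\Ocal(R)$ is the space of functions holomorphic near $R$. The region is {\em Runge} if $\Ncal-R$ has no relatively compact components.

The Behnke--Stein kernel gives a linear operator $T$ with $\bar\partial T\beta=\beta$ for smooth compactly supported $(0,1)$-forms $\beta$. On a fixed region, $T$ is bounded in the $\mathcal C^0$ norm and in the $\mathcal C^1$ norm. For this and for the Mergelyan--Bishop theorem, see \cite{FFW}.

\begin{definition}
Let $M\subset V^\circ$ be connected Runge regions with analytic boundaries, and let $W=V-M^\circ$. The pair $(M,V)$ is elementary if there are $u,\sigma\in\Ocal(W)$ such that
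\begin{itemize}
\item $u$ has no zeros and $u'=\sigma^2$,
\item $|u|=1$ on $\partial M$, and in each component of $W$, $|u|$ equals a constant greater than $1$ along $\partial V$, and
\item $\sigma$ has at most one zero in $W$, which is simple and interior.
\end{itemize}
\end{definition}

Thus the harmonic function $U=\log|u|$ has at most one critical point, and this is a monkey saddle.

\begin{lemma}\label{lem:exh}
Let $S\subset\Ncal$ be compact and let $D\subset\Ncal$ be closed and discrete. There is an exhaustion $M_0,M_1,\ldots$ of $\Ncal$ such that $S\subset M_0^\circ$, $D\cap\partial M_0=\emptyset$, and all the pairs $(M_{k-1},M_k)$ are elementary.
\end{lemma}

\begin{proof}
Call a connected region $V$ {\em good} if each component of $\Ncal-V^\circ$ is non-compact, has connected boundary, and has either one end or infinitely many. Every compact set is interior to a good region. Indeed, start from a canonical region in the sense of \cite{AS}, and enlarge it so as to separate the ends of those complementary components that have finitely many.

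Let $V$ and $\tilde V$ be good, with $V\subset\tilde V^\circ$, and let $E$ be a component of $\Ncal-V^\circ$. Then $E\cap\tilde V$ is connected. Suppose that it has an even number of boundary circles in $\partial\tilde V$. Then $E$ has more than one end, so some component $\tilde E$ of $E-\tilde V^\circ$ has infinitely many. Split the space of ends of $\tilde E$ into two open and closed sets, each infinite or a singleton, and add to $\tilde V$ a compact piece of $\tilde E$ with two new boundary circles separating these sets. The new region is good, and the number of circles has become odd.

A compact surface of genus $g$ with one inner and $2b+1$ outer circles is a stack of $g$ tori with two holes and $b$ spheres with four holes, each having one inner circle. Hence $\Ncal$ is exhausted by connected Runge regions with analytic boundary, the first being as required, such that the difference of two consecutive ones consists of annuli and at most one such piece $\Pi$.

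On an annulus take a conformal map $\zeta$ onto $\{1\le|\zeta|\le\rho\}$ which sends the inner circle to $\s^1$. One of $\zeta'$ and $(\zeta^2)'$ has a square root, so either $u=\zeta$ or $u=\zeta^2$ works. It remains to find $u$ and $\sigma$ on a region obtained from $\Pi$ by removing collars. Cutting the accompanying annuli into three then gives three elementary pairs.

There is an orientation preserving smooth branched covering $y:\Pi\to\{1/2\le|y|\le2\}$ of degree three, sending the inner circle to $\{|y|=1/2\}$, with a single ramification point $P_0$ and with $y(P_0)=1$. Models for it are $y=1/(1+z^3)$ and the function $y$ on the curve $x^3=y(y-1)$. After an isotopy, $y$ is holomorphic near $P_0$. The set $\Gamma=\{|y|=1\}$ is a bouquet of three loops, and $\Pi$ is a regular neighborhood of it.

Let $\tilde u=y$ near $P_0$. Along each loop, let $\tilde u$ run once or twice around $\s^1$, with non-zero speed and in the same sense as $y$. An extra turn changes the variation of $\arg(d\tilde u/\theta)$ by $2\pi$. So we can arrange that $d\tilde u/\theta$ has a continuous square root on $\Gamma$ which is holomorphic near $P_0$. Extend $\tilde u$ smoothly so that $\bar\partial\tilde u$ vanishes to infinite order on $\Gamma$. On a thin regular neighborhood $\tilde\Pi=\{|\log|\tilde u||\le t_0\}$ of $\Gamma$, the only critical point of $\log|\tilde u|$ is $P_0$, and $\partial\tilde u/\theta$ has a continuous square root vanishing only at $P_0$.

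We now use the device of H\"ormander and Wermer \cite{HW}. For small $t>0$, let $\chi_t$ be $1$ within distance $t$ of $\Gamma$ and $0$ beyond distance $2t$, with gradient $O(1/t)$. The function $v=T(\chi_t\bar\partial\tilde u)$ is $O(t^5)$ in $\mathcal C^1(\tilde\Pi)$ and is holomorphic on a fixed disc about $P_0$. Subtracting a holomorphic function of the same size, we make it vanish to order three at $P_0$. Then $u=\tilde u-v$ is holomorphic within distance $t$ of $\Gamma$, the quotient $\partial u/\partial\tilde u$ is close to $1$, and $P_0$ is still the only critical point of $\log|u|$ in $\tilde\Pi$. Therefore $\{|\log|u||\le t^4\}$ is obtained from $\Pi$ by removing collars. It lies within distance $O(t^{4/3})$ of $\Gamma$, and $e^{t^4}u$ has the required properties on it.
\end{proof}

Given an elementary pair, we enlarge $V$ to a region $V^+$ by adding thin collars, bounded by level curves of $U$ and free of zeros of $\sigma$. For small $|x|$, let $M^x$ be the region close to $M$ bounded by $\{U=x\}$. For small $\mu>0$ fix a cut-off function $\chi$ on $V^+$ which is $0$ near $M^{-\mu}$ and $1$ outside $M^{-\mu/2}$. If $f$ is holomorphic on $\{U\ge-\mu\}\subset V^+$, put
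\begin{equation}\label{eq:sharp}
f^\sharp=\chi f-T(f\bar\partial\chi)\in\Ocal(V^+),\quad\text{so that}\quad
\max_{V^+}|f^\sharp-\chi f|\le C\max_{-\mu\le U\le-\mu/2}|f|.
\end{equation}

\subsection{Null curves in $\C^3$}

Let $e_1,e_2$ be the standard basis of $\C^2$. For $a,b\in\C^2$ and $Z\in\C^3$ set
\[
a\diamond b=\big(a_1b_1-a_2b_2,\ \imath(a_1b_1+a_2b_2),\ a_1b_2+a_2b_1\big),\qquad
\mini{Z}=\min_{\vgot\in\s^1}\|{\rm Re}(\vgot Z)\|.
\]
The function $\mini{\cdot}$ is $1$-Lipschitz, $\mini{\lambda Z}=|\lambda|\mini{Z}$, and $\mini{a\diamond a}=\|a\|^2$.

A {\em null pair} $(s,F)$ consists of holomorphic maps into $\C^2$ and $\C^3$ with $F'=s\diamond s$. If $s$ has no zeros, then $F$ is a null curve, and the Weierstrass formulae for the metric and the curvature of $X_\vgot$ read
\begin{equation}\label{eq:K}
\|s\|^4|\theta|^2,\qquad K=-4\,|s_1s_2'-s_2s_1'|^2/\|s\|^8.
\end{equation}
Every null curve on $\Ncal$ arises in this way for a suitable $\theta$, because its Gauss map $\Ncal\to\mathbb{CP}^1$ lifts to $\C^2-\{0\}$.

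\begin{lemma}\label{lem:two}
Let $a/b$ range over a compact subset of the open right half-plane. There is $c>0$ such that, for all $f_1,f_2\in\C$, the vector
\[
Z=\frac{f_1^2}{2a}\,e_1\diamond e_1+\frac{2f_1f_2}{a+b}\,e_1\diamond e_2+\frac{f_2^2}{2b}\,e_2\diamond e_2
\]
satisfies $\mini Z\ge c\,(|f_1|^2+|f_2|^2)/|b|$.
\end{lemma}

\begin{proof}
By homogeneity and compactness, it suffices to show that $\mini Z>0$ if $(f_1,f_2)\neq0$. Write $Z=(A-B,\imath(A+B),2C)$. If ${\rm Re}(\vgot Z)=0$, then $\overline{\vgot A}=\vgot B$ and $\vgot C\in\imath\R$. Hence $\vgot^2AB>0$ and $\vgot^2C^2<0$. This is impossible, since $4AB/C^2=a/b+2+b/a$ has positive real part.
\end{proof}

\begin{lemma}\label{lem:area}
Let $(s,F)$ be a null pair on $\Ncal$, with $s$ free of zeros. If $\{\|X_\vgot\|\le r\}$ is contained in a region $\Omega$, then
\[
\frac{2\Acal_{X_\vgot}(r)}{r^2}\le\int_{\partial\Omega}\frac{\|s\|^2}{\mini F}\,|\theta|.
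\]
\end{lemma}

\begin{proof}
Let $X=X_\vgot$. We may assume that $r$ is a regular value of $\|X\|$. Since $\Delta\|X\|^2=4$, the flux of $\nabla\log\|X\|$ across $\{\|X\|=r\}$ is $2\Acal_X(r)/r^2$. Since $\log\|X\|$ is subharmonic, this is at most the flux across $\partial\Omega$. Finally, $\|\nabla\log\|X\|\|\le1/\mini F$.
\end{proof}

\subsection{Periods}

Call a symmetric bilinear map $Q:\Vcal\times\Vcal\to\C^d$ {\em ample} if every non-trivial linear combination of its components has infinite rank. The next lemma closes periods with a constant that does not depend on the map being corrected.

\begin{lemma}\label{lem:quad}
Let $Q$ be ample and let $k\ge0$. There are a finite dimensional subspace $E\subset\Vcal$, with a norm, and $\eta,C>0$ with the following property. Let $\tilde Q:E\times E\to\C^d$ be symmetric bilinear with $\|\tilde Q-Q|_E\|<\eta$, let $H\subset E$ be a subspace of codimension at most $k$, and let $p_{11},p_{12},p_{22}\in\C^d$. Then there are $\xi_1,\xi_2\in H$ with
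\[
\tilde Q(\xi_\alpha,\xi_\beta)=p_{\alpha\beta}\quad(\alpha\le\beta),\qquad\|\xi_1\|+\|\xi_2\|\le C\max\|p_{\alpha\beta}\|^{1/2}.
\]
\end{lemma}

\begin{proof}
On any subspace of finite codimension, the values $Q(\xi,\xi)$ span $\C^d$. So such a subspace contains $d$ mutually $Q$-orthogonal vectors whose values form a basis, and therefore $Q(\xi,\xi)$ takes every value on it. We can thus choose, one after another, mutually $Q$-orthogonal vectors $y_{a,i}$, $1\le a\le d$, $1\le i\le2k+4$, such that $Q(y_{a,i},y_{a,i})$ is the $a$-th standard vector $\epsilon_a$ of $\C^d$. Let $E_a$ be the span of the $y_{a,i}$ for fixed $a$, and let $E=\bigoplus E_a$.

Given $H$, the $a$-th component of $Q$ has rank at least $4$ on $H\cap E_a$. Hence there are $f_{a,\alpha},f^*_{a,\alpha}\in H\cap E_a$, $\alpha=1,2$, with $Q(f_{a,\alpha},f_{a,\beta})=0$ and $Q(f_{a,\alpha},f^*_{a,\beta})=\delta_{\alpha\beta}\epsilon_a$. At $\xi_\alpha=\sum_af_{a,\alpha}$, the map $(\xi_1,\xi_2)\mapsto(Q(\xi_\alpha,\xi_\beta))_{\alpha\le\beta}$ on $H^2$ vanishes and is a submersion. Apply the implicit function theorem with parameters $(\tilde Q,H)$, and use the compactness of the Grassmannians. It follows that the equations have uniformly bounded solutions for all $(p_{\alpha\beta})$ in a fixed ball about $0$. Homogeneity finishes the proof.
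\end{proof}

\begin{lemma}\label{lem:ample}
The following maps are ample.
\begin{enumerate}[{\sf (i)}]
\item $Q_M(f,g)=\big(\int_{\gamma_a}fg\,\theta\big)_a$ on $\Ocal(\Ncal)$, where $M$ is a connected Runge region and $\{\gamma_a\}$ is a basis of $H_1(M,\Z)$.
\item $Q_*(f,g)=\big(\int_{\Gamma_a}fg\,e^{-\zeta^3}d\zeta\big)_{a=1,2}$ on $\C[\zeta]$, where $\Gamma_a$ comes in along $\R_+$ and goes out along $e^{2\pi\imath a/3}\R_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\sf (i)} Choose the $\gamma_a$ to form a bouquet onto which $M$ retracts. If $\gamma_a$ has a non-zero coefficient in a linear combination, then continuous functions supported on disjoint subarcs of $\gamma_a$ give non-singular Gram matrices of any size. Approximate them by the Mergelyan--Bishop theorem.

{\sf (ii)} Let $\lambda(f)=\sum\lambda_a\int_{\Gamma_a}fe^{-\zeta^3}d\zeta$. If $\lambda(fg)$ has finite rank, then its radical is a non-zero ideal. The identity $\lambda(df/d\zeta)=\lambda(3\zeta^2f)$ shows that this ideal is closed under differentiation. So it is $\C[\zeta]$, and $\lambda=0$. The equations $\lambda(1)=\lambda(\zeta)=0$ now give $\lambda_1=\lambda_2=0$.
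\end{proof}

For $s\in\Ocal(M)^2$ let ${\rm per}_M(s)=\max\|Q_M(s_\alpha,s_\beta)\|$. Apply Lemma \ref{lem:quad} to $Q_M$, with $H=\{\xi\in E\,|\;Q_M(\xi,s_1)=Q_M(\xi,s_2)=0\}$ and $p_{\alpha\beta}=-Q_M(s_\alpha,s_\beta)$. For any region $R$ we obtain $h\in\Ocal(\Ncal)^2$ with
\begin{equation}\label{eq:per}
{\rm per}_M(s+h)=0,\qquad\max_R\|h\|\le C\,{\rm per}_M(s)^{1/2},
\end{equation}
where $C$ depends only on $M$ and $R$.

\section{Main Lemma}

Each step of the construction produces a sequence of null pairs. The geometry of the following step decides which of its terms is kept.

\begin{definition}
Let $(s_n,F_n)$ be null pairs on a fixed neighborhood of a connected region $M$, with $n$ ranging over an infinite set of powers of $2$. The sequence is radial on $M$ if, uniformly on a neighborhood of $\partial M$ as $n\to\infty$,
\begin{enumerate}[{\sf ({R}1)}]
\item $s_n=c_nu_0^n\,(\sigma_0\,\e+o(1))$ and $F_n=\frac1{2n}c_n^2u_0^{2n}\,(u_0\,\e\diamond\e+o(1))$, and
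\item $n/C\le\log|c_nu_0^n|\le Cn$.
\end{enumerate}
Here $\e\in\{e_1,e_2\}$, $c_n>0$, and $C>0$. The functions $u_0$ and $\sigma_0$ are holomorphic and free of zeros near $\partial M$, $u_0'=\sigma_0^2$, and on $\partial M$ the function $|u_0|$ is locally constant with positive outward derivative.
\end{definition}

\begin{lemma}\label{lem:fun}
Let $(M,V)$ be an elementary pair, let $W=V-M^\circ$, let $(s_n,F_n)$ be radial on $M$, let $\varphi$ be as in the Main Theorem, and let $\varepsilon>0$. For every large enough $n$ there is a radial sequence on $V$ each of whose terms $(\hat s,\hat F)$ satisfies the following:
\begin{enumerate}[{\sf ({L}1)}]
\item $\|\hat s-s_n\|+\|\hat s'-s_n'\|+\|\hat F-F_n\|<\varepsilon$ on $M$.
\item $\|\hat s\|>1/\varepsilon$, $\ \|\hat s'\|<\|\hat s\|^{1+\varepsilon}$, and $\|\hat s\|^{2-\varepsilon}<\mini{\hat F}\le\|\hat F\|<\|\hat s\|^{2+\varepsilon}$ on $W$.
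\item For each non-empty compact $S\subset W$ there are a point $P\in S$ and a region $\Omega$, with $M\cup S\subset\Omega\subset V$, such that
\[
\int_{\partial\Omega}\frac{\|\hat s\|^2}{\mini{\hat F}}\,|\theta|\le\varphi(\|\hat s(P)\|).
\]
\end{enumerate}
\end{lemma}

The idea is as follows. We extend $s_n$ to $V$ and add multiples of $u^{2^I}\sigma,u^{2^{I+1}}\sigma,\ldots,u^{2^J}\sigma$, alternately to its two components. The number $m=2^J$ is the index of the new sequence. Where the term $u^{2^j}\sigma$ dominates, the surface has about $2^j$ sheets, so this term may take over only after $\varphi(\|\hat s\|)$ has exceeded $2^j$. Condition \eqref{eq:int} is exactly what allows arbitrarily many of these changes to fit in a thin collar of $\partial M$. The last term alone then carries the surface over the saddle and up to $\partial V$.

In the proof, $m$ is always large in terms of $n$. The constants $C$, and those implicit in $O(\cdot)$ and $\asymp$, are independent of $n$ and $m$.

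\subsection{Preparations}

Let $\tau_j=\inf\{t\ge0\,|\;\varphi(e^t)\ge2^j\}$. By \eqref{eq:int},
\[
\sum_j2^{-j}\tau_j\le\int_0^\infty\sum_{2^j>\varphi(e^t)}2^{-j}\,dt\le\int_0^\infty\frac{2\,dt}{\varphi(e^t)}<\infty.
\]
Countably many summable sequences are eventually dominated by a single summable one. So there is a summable sequence $\omega_j\ge2^{-j/2}$ such that, for each $i$, we have $\omega_j>2^{-j}\tau_{j+i}$ for all large $j$. Setting $t_j=2^{j-1}\omega_{j-1}$, we get
\begin{equation}\label{eq:tj}
t_j\ge2^{(j-1)/2},\qquad2^{-j}t_j\to0,\qquad2^{-j}\varphi(e^{t_j})\to\infty.
\end{equation}

The quotient $(u_0'/u_0)/(u'/u)$ is positive on $\partial M$. Fix $\mu>0$ so small that it has positive real part on the collar $\{-\mu\le U\le4\mu\}$, that {\sf (R1)} and {\sf (R2)} hold there, and that this collar avoids $\partial V$ and the zero of $\sigma$. By the maximum principle there is $C_0>0$ with $\|s_n\|\le e^{C_0n}$ and $\|F_n\|\le e^{2C_0n}$ on $M^{4\mu}$ for large $n$. Put $\kappa=3C_0+2$.

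\begin{claim}\label{cla:ext}
There are $C_1\ge C_0$ and, for large $n$, maps $S_n\in\Ocal(V^+)^2$ such that $\|S_n-s_n\|\le e^{-\kappa n}$ on $M^{2\mu}$ and $\|S_n\|\le e^{C_1n}$ on $V^+$.
\end{claim}

\begin{proof}
By \eqref{eq:sharp}, for a large fixed $p$ the function $y=e^{-5p\mu/2}(u^p)^\sharp$ satisfies $|y|\le e^{-1}$ on $M^{2\mu}$ and $|y|\ge1$ on $\{3\mu\le U\le4\mu\}$. Let $\chi_1$ be a cut-off function equal to $1$ on $M^{3\mu}$ and supported in the interior of $M^{4\mu}$. Fix an integer $q>C_0+\kappa$ and take $S_n=\chi_1s_n-y^{qn}\,T(y^{-qn}s_n\bar\partial\chi_1)$.
\end{proof}

\subsection{The gap series}

Fix a power $\Lambda$ of $2$ with $\Lambda\mu\ge\kappa+C_1+2$. Write $\Lambda n=2^I$ and $m=2^J$. Put
\[
x_I=2\mu,\qquad x_i=x_{i-1}+\omega_i\quad(I<i<J).
\]
For large $n$, all the $x_i$ are smaller than $3\mu$, whatever $J$ is. Define affine functions $\ell_i$ of slope $2^i$, $I\le i\le J$, by $\ell_I(0)=-\kappa n$ and $\ell_{i+1}(x_i)=\ell_i(x_i)$. Let $L=\max_i\ell_i$, and let $j=j(x)$ be the largest index with $\ell_j(x)=L(x)$. Thus $j=I$ for $x<2\mu$ and $j=J$ for $x\ge3\mu$.

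\begin{claim}\label{cla:lines}
The following hold for large $n$.
\begin{enumerate}[{\sf ({a}1)}]
\item For each $x$ there are two consecutive indices, one of them $j$, such that the sum of $2^ie^{\ell_i(x)}$ over all the other indices is at most $4^{-j}e^{L(x)}$.
\item If $x\ge\mu$, then $L(x)\ge(C_1+1)n+t_j$. In particular, $e^{C_1n}\le4^{-j}e^{L(x)}$.
\item If $x\ge4\mu$, then $L(x)\ge C_1n+\mu m$, and $\ell_i(x)\le L(x)-\mu m/2$ for $i<J$. Moreover, $\ell_J(0)\le-\mu m$.
\end{enumerate}
\end{claim}

\begin{proof}
We have $\ell_{i+1}(x)-\ell_i(x)=2^i(x-x_i)$. So $L-\ell_i\ge2^{i-1}\omega_{i-1}$ if $i\ge j+2$, and $L-\ell_i\ge2^{j-2}\omega_{j-1}$ if $i\le j-2$. If $I<j<J$, then $x$ is at distance at least $\omega_j/2$ from one of $x_{j-1}$ and $x_j$, so $L-\ell_i\ge2^{j-2}\omega_j$ for one of $i=j\pm1$. Hence $L-\ell_i\ge2^{\max(i,j)/2-3}$ for all but two consecutive indices. This gives {\sf (a1)}.

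Next, $L(\mu)=(\Lambda\mu-\kappa)n\ge(C_1+2)n$. If $j\le I+1$, then $t_j\le n$ by \eqref{eq:tj}. If $j\ge I+2$, then $L$ increases by $t_j$ on $[x_{j-2},x_{j-1}]\subset[\mu,x]$. This gives {\sf (a2)}. Finally, {\sf (a3)} follows from {\sf (a2)} and $2\mu\le x_{J-1}<3\mu$.
\end{proof}

Let $\e_{I-1},\e_I,\ldots$ be the sequence which alternates between $e_1$ and $e_2$ and starts with $\e_{I-1}=\e$. Set
\[
g_i=e^{\ell_i(0)}u^{2^i},\qquad\delta=\exp(-m^{1/4}),\qquad
\check s=S_n+\sum_{i=I}^J(g_i\sigma)^\sharp\,\e_i+\delta\,g_J^\sharp\,\e_{J+1}.
\]
Note that $|g_i|=e^{\ell_i(U)}$. The last summand will prevent a branch point at the zero of $\sigma$.

\subsection{Closing the periods}

By Claim \ref{cla:ext} and \eqref{eq:sharp}, $\check s-s_n=O(e^{-\kappa n})$ on $M$. So ${\rm per}_M(\check s)=O(e^{-(2C_0+2)n})$. By \eqref{eq:per} there is $\tilde s\in\Ocal(V^+)^2$ with
\[
{\rm per}_M(\tilde s)=0,\qquad\tilde s-\check s=O(e^{-(C_0+1)n})\ \text{ on }V^+.
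\]
From {\sf (a3)} we obtain
\begin{equation}\label{eq:top}
\tilde s=g_J\big(\sigma\e_J+\delta\e_{J+1}+O(e^{-\mu m/3})\big)\quad\text{on }\{U\ge4\mu\}.
\end{equation}

\begin{claim}\label{cla:saddle}
For large $m$ there is $h\in\Ocal(V^+)^2$ which vanishes at the zero of $\sigma$, if there is one, and satisfies ${\rm per}_V(\tilde s+h)=0$. It has the form $h=h_1+\chi g_Jh_2$, with $h_2$ holomorphic and $\|h_1\|+\|h_2\|\le\delta^{1/3}$ on $V^+$.
\end{claim}

\begin{proof}
If $\sigma$ has no zero, then $V$ retracts onto $M$ and we take $h=0$. Suppose that $\sigma(P_0)=0$. Choose a coordinate $z$ at $P_0$ with $u^2=u(P_0)^2e^{-z^3}$. Three gradient lines of $U$ descend from $P_0$ to $\partial M$. The coordinate $z$ extends along them and maps them into the three rays $z^3\ge0$. Joining these lines as in the contours $\Gamma_1,\Gamma_2$, and closing them up inside $M$, we get cycles $\gamma_1^*,\gamma_2^*$ which complete a basis of $H_1(M,\Z)$ to one of $H_1(V,\Z)$.

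Fix $\tilde z\in\Ocal(\Ncal)$ with $\tilde z=z+O(z^2)$ at $P_0$. The map $Q=Q_M\oplus Q_*$ is ample on $\Ocal(\Ncal)\oplus\C[\zeta]$. Let $E$ be given by Lemma \ref{lem:quad} for $Q$ and $k=2\,{\rm rank}\,H_1(V,\Z)+1$. Define $\Theta:E\to\Ocal(V^+)$ by
\[
\Theta(f,q)=f+\big(g_J\,q(m^{1/3}\tilde z)\big)^\sharp .
\]
Let $Q_m$ be the map $Q_V$ for the above basis, with its last two components divided by
\[
\nu=m^{-1/3}g_J(P_0)^2\,(\theta/dz)(P_0).
\]

We claim that $Q_m(\Theta\,\cdot,\Theta\,\cdot)\to Q|_E$ as $m\to\infty$. By {\sf (a3)} and \eqref{eq:sharp}, $\Theta(f,q)-f$ is exponentially small in $m$ on $M$. This deals with the cycles in $M$. On the three gradient lines,
\[
\Theta(f,q)=g_J(P_0)\,e^{-mz^3/2}q(m^{1/3}\tilde z)+O(1),\qquad|g_J(P_0)|\ge e^{\mu m}.
\]
The substitution $\zeta=m^{1/3}z$ and dominated convergence show that the last two components tend to $Q_*$.

Next we estimate $p_{\alpha\beta}=-Q_m(\tilde s_\alpha,\tilde s_\beta)$. Only the last two components can be non-zero. The part of $\gamma_a^*$ in $M^{4\mu}$ contributes $O(e^{2L(4\mu)})$ to the integrals. On the remaining part we use \eqref{eq:top}. The leading form $g_J^2\sigma^2\theta=d\big(g_J^2u/(2m+1)\big)$ is exact, so it also contributes $O(e^{2L(4\mu)})$. The other terms contribute $O(\delta|g_J(P_0)|^2)$. Since $U(P_0)>4\mu$, the quotient $e^{L(4\mu)}/|g_J(P_0)|$ is exponentially small in $m$. Hence $p_{\alpha\beta}=O(m^{1/3}\delta)$.

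Apply Lemma \ref{lem:quad} with
\[
H=\{\xi\in E\,|\;Q_m(\Theta\xi,\tilde s_1)=Q_m(\Theta\xi,\tilde s_2)=0,\ (\Theta\xi)(P_0)=0\},
\]
and set $h=(\Theta\xi_1,\Theta\xi_2)$. Then ${\rm per}_V(\tilde s+h)=0$ and $h(P_0)=0$. The bounds follow from $\|\xi_\alpha\|=O(m^{1/6}\delta^{1/2})$, because the polynomials occurring in $E$ have bounded degree.
\end{proof}

Set $\hat s=\tilde s+h$. Let $\hat F$ be the primitive of $(\hat s\diamond\hat s)\theta$ on $V^+$ which agrees with $F_n$ at a fixed point of $M$. We take $m$ so large that $\delta^{1/3}\le\min\{e^{-\kappa n},m^{-2}\}$. Then $\hat s-s_n=O(e^{-(C_0+1)n})$ on $M^{1/n}$. Cauchy's estimates and integration give {\sf (L1)} for large $n$. Moreover, on $\{U>-\mu/2\}$,
\begin{equation}\label{eq:form}
\hat s=\sigma\sum_{i=I}^Jg_i\e_i+r_1+g_Jr_2,\qquad r_1=S_n+O(e^{-n}),\quad r_2=O(m^{-2}),
\end{equation}
with $r_1$ and $r_2$ holomorphic.

\subsection{The estimates}

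Put $f_1=c_nu_0^n\sigma_0$. Define $w=\max\{|f_1|,|g_I|\}$ on $\{0\le U\le\mu\}$ and $w=e^{L(U)}$ on $\{U>\mu\}$. We write $j=j(U)$.

\begin{claim}\label{cla:est}
The following hold on $W$ for large $n$.
\begin{enumerate}[{\sf ({b}1)}]
\item $\|\hat s\|\le Cw$ and $\|\hat s'\|\le C2^jw$.
\item $\|\hat s\|\ge w/C$ if $U\le4\mu$, and $\|\hat s\|\ge\delta w/C$ otherwise.
\item $\mini{\hat F}\asymp\|\hat F\|\asymp2^{-j}w^2$.
\end{enumerate}
\end{claim}

\begin{proof}
{\em Case 1: $U\le\mu$.} Here $2^j=\Lambda n$. Let $f_2=g_I\sigma$. On the larger collar $\{-\mu/2<U<3\mu/2\}$ we have $\sum_{i>I}|g_i|=o(|g_I|)$ as $n\to\infty$, uniformly in $m$. So {\sf (R1)}, Claim \ref{cla:ext}, and \eqref{eq:form} give
\[
\hat s=f_1\e+f_2\e_I+o(|f_1|+|f_2|)
\]
there. This yields {\sf (b2)} and, by Cauchy's estimates on discs of radius $1/n$, {\sf (b1)}.

Let $Z$ be the vector in Lemma \ref{lem:two}, formed with the basis $\e,\e_I$ and with $a=nu_0'/u_0$, $b=\Lambda nu'/u$. Since $f_1'=(a+O(1))f_1$ and $f_2'=(b+O(1))f_2$, we have $(\hat F-Z)'=o(w^2)$. On $\partial M$ we have $\hat F-Z=o(w^2/n)$, by {\sf (R1)} and {\sf (L1)}. By the choice of $\mu$, both $\log|f_1|$ and $\log|g_I|$ increase at a rate of at least $n/C$ along the gradient lines of $U$. Integrating along these lines gives $\hat F-Z=o(w^2/n)$. Now Lemma \ref{lem:two} gives {\sf (b3)}.

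{\em Case 2: $U>\mu$.} By {\sf (a2)}, \eqref{eq:form}, and Cauchy's estimates, $r_1$, $r_1'$, $g_Jr_2$, and $g_Jr_2'$ are all $O(4^{-j}w)$. Thus {\sf (a1)} gives {\sf (b1)}, and also
\[
\hat s=\sigma\,(g_i\e_i+g_{i+1}\e_{i+1})+O(4^{-j}w),
\]
where $i$ and $i+1$ are the two indices in {\sf (a1)}. This proves {\sf (b2)} outside a small fixed disc about the zero $P_0$ of $\sigma$. Near that disc, $h/g_J$ is $O(\delta^{1/3})$ and vanishes at $P_0$, so it is $O(\delta^{1/3}|\sigma|)$. By \eqref{eq:top},
\[
\|\hat s\|/w\ge\max\{|\sigma|,\delta\}-C\delta^{1/3}|\sigma|-Ce^{-\mu m/3}\ge\delta/2
\]
on the disc. This completes {\sf (b2)}.

Since $u'=\sigma^2$, the $\diamond$-square of $\sigma\sum g_i\e_i$ is the derivative of
\[
Y=\sum_{i,k=I}^J\frac{u\,g_ig_k}{2^i+2^k+1}\,\e_i\diamond\e_k.
\]
Every point $P\in V^+$ with $U(P)>\mu$ is joined to $\partial M$ by a possibly broken gradient line of $U$, of bounded length, on which $U\le U(P)$. On this line, by \eqref{eq:form},
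\[
\|(\hat F-Y)'\|\le Cw(P)\big(e^{C_1n}+m^{-2}w(P)\big).
\]
On $\partial M$ we have $\hat F-Y=O(e^{2C_1n})$. Hence {\sf (a2)} gives
\begin{equation}\label{eq:Y}
\hat F=Y+O(4^{-j}w^2).
\end{equation}
By {\sf (a1)}, we may discard from $Y$, with the same error, all the terms which involve an index other than $i$ and $i+1$. What remains is $u$ times the vector in Lemma \ref{lem:two} for $g_i$, $g_{i+1}$, $a=2^i+1/2$, and $b=2^{i+1}+1/2$. This proves {\sf (b3)}.
\end{proof}

We can now finish the proof of Lemma \ref{lem:fun}. First,
\begin{equation}\label{eq:low}
\log\|\hat s\|\ge t_j\ge2^{(j-1)/2}\quad\text{on }W.
\end{equation}
This follows from {\sf (b2)} and \eqref{eq:tj}, together with {\sf (R2)} if $U\le\mu$, with {\sf (a2)} if $\mu<U\le4\mu$, and with {\sf (a3)} if $U>4\mu$. In particular $\|\hat s\|\to\infty$ and $2^j=\|\hat s\|^{o(1)}$, uniformly as $n\to\infty$. Where $U>4\mu$ we have $w\ge e^{\mu m}$, so $\delta=w^{-o(1)}$. Thus Claim \ref{cla:est} implies {\sf (L2)}.

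For {\sf (L3)}, let $P$ maximize $U$ on $S$, and let $j=j(U(P))$. Take $\Omega=M^{U(P)}$ if $U(P)\le3\mu$, and $\Omega=V$ otherwise. In both cases $j(U)=j$ on $\partial\Omega$. By {\sf (b1)} and {\sf (b3)}, the integral in {\sf (L3)} is at most $C2^j$. By \eqref{eq:tj} and \eqref{eq:low}, $C2^j\le\varphi(e^{t_j})\le\varphi(\|\hat s(P)\|)$ for large $n$.

Finally, fix $n$ and let $J\to\infty$ through even values, so that $\e_J$ is constant. Near $\partial V$, \eqref{eq:form}, \eqref{eq:Y}, and {\sf (a3)} give
\[
\hat s=g_J(\sigma\e_J+o(1)),\qquad\hat F=\frac{g_J^2}{2m}\big(u\,\e_J\diamond\e_J+o(1)\big),\qquad\mu m\le\log|g_J|\le mU.
\]
So the pairs $(\hat s,\hat F)$, indexed by $m$, form a radial sequence on $V$.\qed

\section{Main results}

Every open Riemann surface admits a holomorphic immersion $f$ into $\C$ \cite{GN}, and hence the null curve $(f,\imath f,0)$. So the Main Theorem is contained in the following approximation result.

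\begin{theorem}\label{th:main}
Let $F^0:\Ncal\to\C^3$ be a null curve, let $S\subset\Ncal$ be compact, let $\varepsilon>0$, and let $\varphi$ be as in the Main Theorem. There is a null curve $F:\Ncal\to\C^3$ which satisfies {\sf (A)}, {\sf (B)}, {\sf (C)}, and $\|F-F^0\|<\varepsilon$ on $S$.
\end{theorem}

\begin{proof}
Choose $\theta$ so that $(s^0,F^0)$ is a null pair for some $s^0$. We assume $s^0_2\not\equiv0$; the case $s_1^0\not\equiv0$ is symmetric. Take the exhaustion in Lemma \ref{lem:exh}, with $D$ the zero set of $s^0_2$, and write $W_k=M_k-M_{k-1}^\circ$.

We first construct a radial sequence on $M_0$. Use the notation attached to the pair $(M_0,M_1)$, with $\mu$ so small that $S\subset M_0^{-\mu}$ and $\sigma s_2^0\ne0$ on $\{|U|\le\mu\}$. Let $c_n=e^{\mu n/4}$. The map $s^0+(c_nu^n\sigma)^\sharp e_1$ differs from $s^0$ by $O(e^{-\mu n/4})$ on $M_0^{-\mu/2}$. By \eqref{eq:per}, its periods on $M_0$ can be closed by adding a term which is $O(e^{-\mu n/8})$ on $M_1$. Call the result $s_n$, and let $F_n$ be the corresponding primitive which agrees with $F^0$ at a point of $M_0^{-\mu}$. On $\{|U|\le\mu/8\}$,
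\[
s_n=c_nu^n\sigma e_1+O(1),\qquad F_n=\frac{c_n^2u^{2n+1}}{2n+1}\,e_1\diamond e_1+O(|c_nu^n|),
\]
so the sequence is radial on $M_0$. It converges to $(s^0,F^0)$ on $M_0^{-\mu/2}$, and the second component of $s_n$ converges to $s^0_2$ on $M_0$. After discarding finitely many terms, we therefore have $\|F_n-F^0\|<\varepsilon/2$ on $S$ and $\|s_n\|\ge\varrho$ on $M_0$, for some $\varrho>0$.

Put $\varepsilon_k=2^{-k}\min\{\varepsilon,\varrho,1\}/10$. Given a radial sequence on $M_k$, apply Lemma \ref{lem:fun} to $(M_k,M_{k+1})$ and $\varepsilon_{k+1}$. This selects a term $(s^{(k)},F^{(k)})$ of the sequence and produces a radial sequence on $M_{k+1}$. By recursion, for each $k\ge1$ the pair $(s^{(k)},F^{(k)})$ satisfies {\sf (L1)} with respect to $(s^{(k-1)},F^{(k-1)})$, and satisfies {\sf (L2)} and {\sf (L3)} on $W_k$, with $\varepsilon_k$ in place of $\varepsilon$.

By {\sf (L1)}, these pairs converge to a null pair $(s,F)$ on $\Ncal$, and
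\begin{equation}\label{eq:lim}
\|s-s^{(k)}\|+\|s'-(s^{(k)})'\|+\|F-F^{(k)}\|\le\varepsilon_k\quad\text{on }M_k,\quad k\ge0.
\end{equation}
In particular $\|F-F^0\|<\varepsilon$ on $S$. By {\sf (L2)} and the choice of $\varrho$, the map $s$ has no zeros, so $F$ is a null curve. Also, at infinity in $\Ncal$,
\[
\|s\|\to\infty,\qquad\mini F=\|s\|^{2+o(1)},\qquad\|F\|=\|s\|^{2+o(1)},\qquad\|s'\|\le\|s\|^{1+o(1)}.
\]
Hence $\mini F\to\infty$, which is {\sf (A)}. By \eqref{eq:K}, $|K|\le4\|s'\|^2/\|s\|^6\le\|F\|^{-2+o(1)}$, which is {\sf (B)}.

To check {\sf (C)}, let $r>\max_{M_1}\|F\|$ and $\vgot\in\s^1$. Let $k$ be the least index with $\{\|X_\vgot\|\le r\}\subset M_k$. Apply {\sf (L3)} to the set $W_k\cap\{\|X_\vgot\|\le r\}$, obtaining $P$ and $\Omega$. By {\sf (L2)} and \eqref{eq:lim}, $\|s^{(k)}(P)\|\le\mini{F(P)}\le r$. The same two properties and Lemma \ref{lem:area} give
\[
\frac{2\Acal_{X_\vgot}(r)}{r^2}\le\int_{\partial\Omega}\frac{\|s\|^2}{\mini F}|\theta|\le2\int_{\partial\Omega}\frac{\|s^{(k)}\|^2}{\mini{F^{(k)}}}|\theta|\le2\varphi(\|s^{(k)}(P)\|)\le2\varphi(r).\qedhere
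\]
\end{proof}

The next proposition is the extrinsic form of the classical criteria of Ahlfors and Milnor \cite{Gr,Mi}. Its first part shows that \eqref{eq:int} cannot be weakened for any hyperbolic $\Ncal$.

\begin{proposition}\label{pro:sharp}
Let $X:\Ncal\to\R^3$ be a proper conformal minimal immersion. Then $\Ncal$ is parabolic in each of the following cases.
\begin{enumerate}[{\sf (i)}]
\item $\Acal_X(r)\le r^2\varphi(r)$ for large $r$, and the integral \eqref{eq:int} diverges.
\item $\limsup|K|\,\|X\|^2\log\|X\|<1$ at infinity.
\end{enumerate}
\end{proposition}

\begin{proof}
{\sf (i)} The integral of $\|\nabla\|X\|\|$ over $\{\|X\|=r\}$ is $2\Acal_X(r)/r\le2r\varphi(r)$. Let $\psi(r)=\int_{r_0}^r\frac{dt}{t\varphi(t)}$, with $r_0$ large. By the coarea formula, the Dirichlet integral of $\psi(\|X\|)/\psi(R)$ over $\{r_0<\|X\|<R\}$ is at most $2/\psi(R)$. This tends to $0$ as $R\to\infty$, so $\{\|X\|\le r_0\}$ has zero capacity.

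{\sf (ii)} Since $\|X\|^2K\to0$, the Hessian of $\|X\|^2/2$ is asymptotic to the metric. Integrating along minimizing geodesics shows that $\|X\|/d\to1$, where $d$ is the intrinsic distance to a fixed point. So $K\ge-1/(d^2\log d)$ for large $d$. Every solution of $y''=y/(t^2\log t)$ is $O(t\log t)$, so volume comparison gives $\Acal_X(r)=O(r^2\log r)$. Now use {\sf (i)}.
\end{proof}

Finally, the rate in {\sf (ii)} is attained, up to the constant, by a hyperbolic surface.

\begin{proposition}\label{pro:disc}
Formula \eqref{eq:disc} defines a null curve on the unit disc which satisfies {\sf (A)} and
\[
|K|=O\Big(\frac1{\|F\|^2\log\|F\|}\Big),\qquad\Acal_{X_\vgot}(r)=O\big(r^2(\log r)^{3/2}\big).
\]
\end{proposition}

\begin{proof}
Write $s=\sum g_i\e_i$, where $g_i=e^{i^2}z^{i^3}$ and the $\e_i$ alternate between $e_1$ and $e_2$. Let $|z|=e^{-x}$, $d_i=3i^2+3i+1$, and $x_i=(2i+1)/d_i$. Then
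\[
\log|g_{i+1}/g_i|=d_i(x_i-x),\qquad x_{i-1}-x_i=\frac{6i^2-2}{d_{i-1}d_i}>0.
\]
Let $g_j$ be a term of largest modulus. For $i>j$ we have $x\ge x_{i-1}$, so $|g_{i+1}/g_i|\le e^{-2}$. For $1\le i<j$ we have $x\le x_i$, so $|g_{i-1}/g_i|\le e^{-4/7}$. The other terms with the parity of $j$ therefore add up to at most
\[
\Big(\frac{e^{-2}}{1-e^{-4}}+\frac{e^{-4/7}}{1-e^{-8/7}}\Big)|g_j|<0.97\,|g_j|.
\]
Hence $\|s\|\ge0.03\max_i|g_i|$, and $F$ is an immersion.

Now put $x=2/(3y)$ and $w=e^{y^2/3}$, and let $y\to\infty$. We have
\[
|g_i|=w\exp\Big(-\frac{(i-y)^2(y+2i)}{3y}\Big)\le w\,e^{-(i-y)^2/3}.
\]
It follows that $\|s\|\asymp w$ and $zs'-y^3s=\sum(i^3-y^3)g_i\e_i=O(y^2w)$. By \eqref{eq:K}, $|K|=O(y^4w^{-4})$. Moreover,
\[
\frac1{i^3+k^3+1}-\frac1{2y^3}=O\big(y^{-4}(1+|i-y|+|k-y|)^4\big),
\]
and so
\[
F=\sum_{i,k}\frac{z\,g_ig_k}{i^3+k^3+1}\,\e_i\diamond\e_k=\frac{z}{2y^3}\,s\diamond s+O(y^{-4}w^2).
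\]
Thus $\mini F\asymp\|F\|\asymp y^{-3}w^2$. This gives {\sf (A)}, and also $|K|\,\|F\|^2=O(y^{-2})=O(1/\log\|F\|)$. The area bound is Lemma \ref{lem:area} for the disc $\Omega=\{y\le2\sqrt{\log r}\}$.
\end{proof}

\end{document}
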